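# Poisson and Lichnerowicz–Jacobi cohomology of all real reductive Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** De León, López, Marrero and Padrón computed the Lichnerowicz–Jacobi cohomology and homology of the dual and of the unit sphere of a compact Lie algebra. We remove the compactness hypothesis. For every real reductive Lie algebra we compute, in all degrees, the smooth Poisson cohomology of the dual. We deduce the Lichnerowicz–Jacobi cohomology and homology of the dual and of the sphere of non-nilpotent rays. We determine the semisimple Lie algebras whose second Poisson cohomology vanishes. We also disprove the Dufour–Zung conjecture on Poisson linearization in real rank one.

## 1. Introduction

### Known results

Let $\mathfrak g$ be a real Lie algebra of dimension $n\ge1$. Its dual $\mathfrak g^*$ is a Poisson manifold, and the unit sphere $\mathbb S(\mathfrak g)\subset\mathfrak g^*$ is a Jacobi manifold. When $\mathfrak g$ is the Lie algebra of a compact group, de León, López, Marrero and Padrón [LLMP, §§3.3.2, 3.6] proved

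$$H^k_{LJ}(\mathfrak g^*)\cong\big(H^k(\mathfrak g)\oplus H^{k-1}(\mathfrak g)\big)\otimes \mathrm{Inv},\qquad H^k_{LJ}(\mathbb S(\mathfrak g))\cong H^k(\mathfrak g)\otimes \mathrm{Inv}.\tag{1}$$

Here $\mathrm{Inv}$ is the algebra of invariant smooth functions on the manifold in question. They obtained the homology from Vaisman's duality theorem [V]. Formula (1) rests on the work of Ginzburg and Weinstein [GW] on the Poisson cohomology

$$H_\pi^\bullet:=H^\bullet(\mathfrak g,C^\infty(\mathfrak g^*)),$$

which uses averaging over a compact group.

To my knowledge, $H_\pi$ has since been computed for only two noncompact simple Lie algebras, $\mathfrak{sl}_2(\mathbb R)$ and $\mathfrak{sl}_2(\mathbb C)$, both by Mărcuț and Zeiser [MZ1, MZ2]. Other known linear cases include dimension three [HZ] and the "book" algebras [BL].

A Lie algebra is *Poisson non-degenerate* if every smooth Poisson structure with that linear part at a zero is linearizable there. For semisimple $\mathfrak g$ with maximal compact subalgebra $\mathfrak k$, the following is known.

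- Compact algebras [C] and $\mathfrak{so}(3,1)$ [MZ2] are non-degenerate.
- Algebras of real rank at least two are degenerate [W].
- Algebras of real rank one with $\mathfrak k$ not semisimple are degenerate (Monnier and Zung, see [DZ, §4.3]).

Dufour and Zung conjectured that all the remaining ones, those of real rank one with $\mathfrak k$ semisimple, are non-degenerate. See the introduction of [MZ2].

### Notation

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be reductive, with Cartan involution $\theta$ and with its centre contained in $\mathfrak k$. Let $\kappa$ be an invariant form that is the Killing form on $[\mathfrak g,\mathfrak g]$ and is negative definite on the centre. We identify $\mathfrak g^*$ with $\mathfrak g$ by $\kappa$ and put $|x|^2=-\kappa(x,\theta x)$.

Let $G=K\exp\mathfrak p$ be the product of $\mathrm{Int}[\mathfrak g,\mathfrak g]$ and a torus, with Lie algebra $\mathfrak g$. It is a connected semialgebraic matrix group, in which $K$ consists of orthogonal matrices and $\mathfrak p$ of traceless symmetric matrices. We write $gx$ for $\mathrm{Ad}(g)x$.

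Centralizers of semisimple elements of $\mathfrak g$ fall into finitely many conjugacy classes. Choose a $\theta$-stable representative $\mathfrak l$ of each class. We attach the following objects to $\mathfrak l$.

- Write $\mathfrak l=\mathfrak c\oplus\mathfrak l'$, where $\mathfrak c$ is the centre and $\mathfrak l'=[\mathfrak l,\mathfrak l]$. The set $\mathfrak c^\circ=\{z\in\mathfrak c:\ker\operatorname{ad}z=\mathfrak l\}$ is the complement in $\mathfrak c$ of finitely many proper subspaces.
- $N$ is the normalizer of $\mathfrak l$ in $G$, $L$ is its identity component, and $K_L=K\cap L$. One has $N=(N\cap K)\exp(\mathfrak l\cap\mathfrak p)$. The group $\Gamma_{\mathfrak l}=N/L=(N\cap K)/K_L$ is finite.
- $A_{\mathfrak l}^\bullet=H^\bullet(\mathfrak k\oplus\mathfrak l,\ \mathfrak k\cap\mathfrak l)$ is relative Lie algebra cohomology for the diagonal embedding. It is finite-dimensional.
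- $q=(q_1,\dots,q_r)$ are free homogeneous generators of the invariant polynomials on $\mathfrak l'$.
- $\mathcal F(\mathfrak c^\circ)$ is the space of smooth functions on $\mathfrak c$ that vanish to infinite order on $\mathfrak c\setminus\mathfrak c^\circ$.

Put

$$B_{\mathfrak l}^\bullet=\big(\mathcal F(\mathfrak c^\circ)[[q]]\otimes A_{\mathfrak l}^\bullet\big)^{\Gamma_{\mathfrak l}}.$$

Restricting a $K$-invariant cocycle to $\mathfrak l$ and taking its Taylor series along $\mathfrak c$ gives an algebra homomorphism, defined in §2.3:

$$\rho_{\mathfrak l}:H_\pi^\bullet\longrightarrow\big(C^\infty(\mathfrak c)[[q]]\otimes A_{\mathfrak l}^\bullet\big)^{\Gamma_{\mathfrak l}}.$$

### New results

**Theorem A.** *Let $\mathfrak g$ be any real reductive Lie algebra, and put $\mathrm{Fil}_m=\bigcap_{\dim\mathfrak l>m}\ker\rho_{\mathfrak l}$. Then $0=\mathrm{Fil}_0\subset\dots\subset\mathrm{Fil}_n=H_\pi$, and the maps $\rho_{\mathfrak l}$ induce isomorphisms*

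$$\mathrm{Fil}_m/\mathrm{Fil}_{m-1}\ \cong\bigoplus_{\dim\mathfrak l=m}B_{\mathfrak l}.$$

*In particular, a class vanishes if and only if every $\rho_{\mathfrak l}$ kills it, and the Poisson differential has closed range.*

Let $\mathbb S^\circ(\mathfrak g)\subset\mathbb S(\mathfrak g)$ be the open dense set of non-nilpotent rays. It is the whole sphere when $\mathfrak g$ is compact. Let $Q\ge0$ be a homogeneous invariant polynomial whose zero set is the nilpotent cone, such as a sum of suitable even powers of the basic invariants. Radial projection identifies $\{Q=1\}$ with $\mathbb S^\circ(\mathfrak g)$.

**Theorem B.** *Let $\mathfrak g$ be real reductive.*

1. *With $H_\pi$ as in Theorem A, $H^k_{LJ}(\mathfrak g^*)\cong H^{LJ}_{n+1-k}(\mathfrak g^*)\cong H^k_\pi\oplus H_\pi^{k-1}$.*
2. *Restriction to $\{Q=1\}$ and duality give*
$$H^k_\pi/(Q-1)H^k_\pi\ \cong\ H^k_{LJ}(\mathbb S^\circ(\mathfrak g))\ \cong\ H^{LJ}_{n-k}(\mathbb S^\circ(\mathfrak g)).$$
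*The $m$-th quotient of the induced filtration is*
$$\bigoplus_{\dim\mathfrak l=m}\big(\mathcal F(\mathfrak c^\circ\cap\mathbb S)[[q]]\otimes A^k_{\mathfrak l}\big)^{\Gamma_{\mathfrak l}},$$
*where $\mathcal F(\mathfrak c^\circ\cap\mathbb S)$ consists of the smooth functions on the unit sphere of $\mathfrak c$ that vanish to infinite order outside $\mathfrak c^\circ$.*

It was observed in [LLMP, §3.6] that $H^2_{LJ}(\mathbb S(\mathfrak g))=0$ for compact semisimple $\mathfrak g$. The next theorem finds all cases of such vanishing.

**Theorem C.** *For semisimple $\mathfrak g$ the following are equivalent:*

1. $H^2_\pi=0$;
2. $H^2_{LJ}(\mathbb S^\circ(\mathfrak g))=0$;
3. *$\mathfrak g$ is compact, or is the sum of $\mathfrak{so}(2j+1,1)$, $j\ge1$, and a compact ideal (possibly zero).*

**Theorem D.** *Let $\mathfrak g$ be noncompact and semisimple, with $\mathfrak k$ semisimple and $\operatorname{rank}\mathfrak k=\operatorname{rank}\mathfrak g$. Then $\mathfrak g$ is Poisson degenerate. Hence the Dufour–Zung conjecture fails for $\mathfrak{so}(2j,1)$ with $j\ge2$, for $\mathfrak{sp}(j,1)$ with $j\ge1$, and for $\mathfrak f_{4(-20)}$.*

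Two questions are not settled here. For noncompact $\mathfrak g$ we do not compute the cohomology of the sphere with the nilpotent rays included. We also do not decide whether $\mathfrak{so}(2j+1,1)$, $j\ge2$, is non-degenerate. These are now the only undecided simple Lie algebras.

### Comparison with the known cases

One has $A_{\mathfrak g}=H(\mathfrak g)$. For a Cartan subalgebra $\mathfrak l=\mathfrak t\oplus\mathfrak a$, with $\mathfrak t\subset\mathfrak k$ and $\mathfrak a\subset\mathfrak p$, the relative complex is the tensor product of $\Lambda\mathfrak a^*$ with the $\mathfrak t$-invariant cochains of $\mathfrak k$. Thus

$$A_{\mathfrak t\oplus\mathfrak a}=H(\mathfrak k)\otimes\Lambda\mathfrak a^*,\tag{2}$$

and $\Gamma_{\mathfrak l}$ acts trivially on $H(\mathfrak k)$ because $K$ is connected.

If $\mathfrak g$ is compact, then $A_{\mathfrak l}=H(\mathfrak g)$ with trivial $\Gamma_{\mathfrak l}$-action for every $\mathfrak l$. The natural map from $H(\mathfrak g)\otimes\mathrm{Inv}$ is then bijective on the filtration quotients, and we recover (1).

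For $\mathfrak{sl}_2(\mathbb R)$, the case $\mathfrak l=\mathfrak g$ gives $\mathbb R[[q]]$ in degrees 0 and 3. The two Cartan subalgebras together give 3, 4 and 1 copies of $\mathcal F(0,\infty)$ in degrees 0, 1 and 2. For $\mathfrak{sl}_2(\mathbb C)$, the Cartan subalgebra gives even flat functions on $\mathbb C$ in degrees 0 and 3, and odd ones in degrees 1 and 4. These answers agree with [MZ1, MZ2].

Several ideas in the proof have precedents. Separating flat from formal cohomology and retracting orbits onto a compact part come from [MZ1, MZ2]. Combining a stratification with Borel's lemma follows [AG, AGKL]. The neighbourhoods in §4 are a form of Luna's slices. The main new steps are Propositions 3, 6 and 7.

## 2. Tools

### 2.1 Flat functions

"Nash" means smooth and semialgebraic. We use the basic facts of [BCR]. A semialgebraic function of one variable has polynomial growth. Applied to $t\mapsto\sup_{w\le t}u$, this gives:

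**(Ł)** *If $u,w\ge0$ are semialgebraic and $u$ is bounded on each set $\{w\le t\}$, then $u\le C(1+w)^M$ for some $C,M$.*

Let $S$ be a Nash submanifold of a Euclidean space. A *weight* for $S$ is a continuous semialgebraic function $\delta\ge0$ on $\overline S$ with zero set $\overline S\setminus S$. The sets $\{|x|\le R,\ \delta\ge\varepsilon\}$ are compact subsets of $S$. By (Ł), on bounded sets each weight is at most a constant times a positive power of any other.

Let $\partial_i$ be the orthogonal projections of the coordinate vector fields to $TS$, and let $\partial_I$ denote their compositions. A smooth function $f$ on $S$ is:

- *tempered* if, for every $I$ and $R$, $\partial_If=O(\delta^{-M})$ on $\{|x|\le R\}$ for some $M$;
- *flat* if, for every $I$, $R$ and $b$, $\partial_If=O(\delta^{b})$ on $\{|x|\le R\}$.

No condition is imposed at infinity. Write $\mathcal F(S)$ for the flat functions, and $\mathcal F(S,E)$ for the flat sections of a Nash subbundle $E$ of a trivial bundle.

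By (Ł), Nash functions are tempered. The same bounds hold simultaneously for all local branches of a Nash function on a finite Nash covering of $S$. A tempered function times a flat function is flat. For $\Phi:S\to S$ the chain rule keeps its usual form, $\partial_i(f\circ\Phi)=\sum_k(\partial_kf\circ\Phi)\,\partial_i\Phi_k$.

For a closed set $Z$, let $I(Z)$ be the smooth functions on the ambient space that vanish to infinite order on $Z$. If $S$ is open with complement $Z$, extension by zero identifies $\mathcal F(S)$ with $I(Z)$.

**Lemma 1 (Borel's lemma).** *Let $Z'\subset Z$ be closed semialgebraic sets such that $S=Z\setminus Z'$ is a Nash submanifold. The filtration of $I(Z')/I(Z)$ by order of vanishing along $S$ is separated and complete. Its $j$-th quotient is canonically $\mathcal F(S,E_j)$, where $E_j$ is the $j$-th symmetric power of the conormal bundle of $S$.*

For functions that also decay rapidly at infinity, this is [AG, Lemmas B.0.8 and B.0.9], restated in [AGKL, §2.2], applied to the complement of $Z'$. Our version follows by a locally finite partition of unity on the ambient space with compactly supported members.

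We also use a standard principle. A filtered map of separated complete filtered complexes is a quasi-isomorphism if it is one on each graded quotient.

### 2.2 A homotopy formula

Let $S$ be a $G$-manifold and $E\to S$ an equivariant vector bundle. Put $\xi_S(x)=\frac d{ds}\big|_0\exp(s\xi)x$. For a smooth map $\gamma:S\to G$ and $\omega\in C^k(\mathfrak g,C^\infty(S,E))$, define

$$J_\gamma(x)\xi=\mathrm{Ad}(\gamma(x))\xi+d\gamma_x(\xi_S(x))\,\gamma(x)^{-1},$$

$$(\gamma^*\omega)(\xi_1,\dots,\xi_k)(x)=\gamma(x)^{-1}\,\omega\big(J_\gamma(x)\xi_1,\dots,J_\gamma(x)\xi_k\big)(\gamma(x)x).$$

For a smooth map $a:S\to\mathfrak g$ and $\gamma_t=\exp(ta)$, define

$$(h_t\omega)(\xi_2,\dots,\xi_k)(x)=\gamma_t(x)^{-1}\,\omega\big(a(x),J_{\gamma_t}(x)\xi_2,\dots,J_{\gamma_t}(x)\xi_k\big)(\gamma_t(x)x).$$

**Lemma 2.** *The map $\gamma^*$ is a chain map, and $-\partial_t\gamma_t^*=dh_t+h_td$.*

*Proof.* For $x\in S$ define an $E_x$-valued form on $G$ by its values on left translates of the $\xi_i$:

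$$\omega^x_g(\xi_1,\dots,\xi_k)=g\cdot\omega(\xi_1,\dots,\xi_k)(g^{-1}x).$$

This identifies cochains with smooth families $(\omega^x)$ that are equivariant under left translation. It turns $d$ into the de Rham differential.

The maps $\Psi^x(g)=g\,\gamma(g^{-1}x)^{-1}$ satisfy $\Psi^{hx}(hg)=h\Psi^x(g)$. So $(\Psi^x)^*\omega^x$ is again such a family. At $g=1$, the map $\Psi^x$ has value $\gamma(x)^{-1}$ and left logarithmic derivative $J_\gamma(x)$. Hence this family corresponds to $\gamma^*\omega$.

For $\gamma=\gamma_t$, the left logarithmic derivative of $\Psi^x(1)$ in $t$ is $-a(x)$. The second assertion is therefore Cartan's homotopy formula. ∎

### 2.3 The maps $\rho_{\mathfrak l}$

For a smooth $L$-module $M$, on which the summand $\mathfrak k$ acts trivially, put

$$D^\bullet(M)=C^\bullet(\mathfrak k\oplus\mathfrak l,\mathfrak k\cap\mathfrak l;M)=\mathrm{Hom}_{K_L}\big(\Lambda^\bullet(\mathfrak k+\mathfrak l),M\big).$$

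The identification uses $(\xi,\eta)\mapsto\eta-\xi$. This is the complex of $M$-valued forms on $LK\subset G$ that are left $L$-equivariant and right $K$-invariant.

If $M$ is a smooth Fréchet $G$-module, then $C(\mathfrak g,M)^K$ is the complex of left $G$-equivariant, right $K$-invariant forms on $G$. It computes $H(\mathfrak g,M)$, because $K$ is compact and connected. Restricting forms to $LK$, that is, restricting arguments to $\mathfrak k+\mathfrak l$, is a chain map $C(\mathfrak g,M)^K\to D(M)$.

Let $P_j$ be the homogeneous polynomials of degree $j$ on $\mathfrak l'$. Restricting functions to $\mathfrak l$ and expanding along $\mathfrak c$ is $N$-equivariant. We obtain a multiplicative chain map

$$C(\mathfrak g,C^\infty(\mathfrak g))^K\longrightarrow\prod_{j\ge0}\big(C^\infty(\mathfrak c)\otimes D(P_j)\big)^{\Gamma_{\mathfrak l}}.\tag{3}$$

The Casimir element of $\mathfrak l'$ is invertible on each nontrivial irreducible summand of $P_j$. By Wigner's lemma [BW, I.4] it acts as zero on relative cohomology. Hence $H(D(P_j))=P_j^{\mathfrak l}\otimes A_{\mathfrak l}$. We define $\rho_{\mathfrak l}$ to be the map that (3) induces in cohomology.

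## 3. Non-semisimple elements contribute nothing

Let $\lambda_1(x)\le\dots\le\lambda_n(x)$ be the moduli of the eigenvalues of $\operatorname{ad}x$, and put $\lambda_{n+1}=1+\lambda_n$. These functions are continuous, semialgebraic and invariant. Define closed invariant semialgebraic sets

$$Z_m=\{\lambda_m=0\},\qquad W_m=Z_{m+1}\cup\{x:\dim\ker\operatorname{ad}x\ge m\}.$$

Then $Z_1=\mathfrak g$, $Z_{n+1}=\emptyset$, and $Z_{m+1}\subset W_m\subset Z_m$ for $1\le m\le n$.

Let $x=s+\nu$ be the Jordan decomposition. Then $x\in Z_m\setminus Z_{m+1}$ exactly when $\dim\ker\operatorname{ad}s=m$. Such an $x$ lies in $W_m$ exactly when $\nu=0$.

**Proposition 3.** *$H^\bullet(\mathfrak g,I(W_m)/I(Z_m))=0$.*

*Proof.* **Step 1: a contracting direction.** Let $x=s+\nu\in Z_m\setminus W_m$. By the Jacobson–Morozov theorem, $\nu$ belongs to an $\mathfrak{sl}_2$-triple commuting with $s$. Let $h$ be its neutral element. Let $\mathfrak g_{\ge i}(x)$ be the sum of the eigenspaces of $\operatorname{ad}h$ with eigenvalue at least $i$. The representation theory of $\mathfrak{sl}_2$ gives

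$$\mathfrak g_{\ge i}(x)=\sum_{j,k\ge0,\ j-k\ge i}\operatorname{im}(\operatorname{ad}\nu)^j\cap\ker(\operatorname{ad}\nu)^{k+1}.$$

So this flag depends only on $x$, semialgebraically and $G$-equivariantly. Also $s\in\mathfrak g_{\ge0}(x)$ and $\nu\in\mathfrak g_{\ge2}(x)$.

Write $h=gh_0$ with $h_0\in\mathfrak p$. Write $g=kb$, with $k\in K$ and $b$ in the parabolic subgroup preserving the flag of $h_0$. Then $kh_0\in\mathfrak p$ has the same flag as $h$. Put $a(x)=-kh_0$.

The symmetric operator $\operatorname{ad}a(x)$ equals $-i$ on the orthogonal complement of $\mathfrak g_{\ge i+1}$ in $\mathfrak g_{\ge i}$. Hence $a(x)$ is determined by the flag, is Nash wherever the flag is, and has eigenvalues in $[-n,n]$.

With $\gamma_t=\exp(ta)$ we have orthogonal sums $x=\sum_{i\ge0}x_i$ and $\gamma_t(x)x=\sum_{i\ge0}e^{-it}x_i$. For $t\ge0$ this gives

$$|\gamma_t(x)x|\le|x|,\qquad|\gamma_t(x)x-x_0|\le e^{-t}|x|.\tag{4}$$

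Moreover $x_0=\lim_{t\to\infty}\gamma_t(x)s$ lies in $W_m$, because $s\in W_m$ and $W_m$ is closed and invariant.

**Step 2: reduction to one stratum.** Let $Z$ be closed, invariant and semialgebraic, with $W_m\subsetneq Z\subset Z_m$. The set $Z\setminus W_m$ contains a relatively open Nash submanifold on which the flag is Nash and whose complement has smaller dimension. By equivariance of the flag, its $G$-saturation $S$ has the same properties. Put $Z'=Z\setminus S$.

Starting from $Z=Z_m$ and iterating, we reach $W_m$ in finitely many steps. By Lemma 1, it suffices to show that $C(\mathfrak g,\mathcal F(S,E_j))$ is acyclic for each such $S$ and each $j$. Here $E_j\subset S\times\mathrm{Sym}^j\mathfrak g^*$.

**Step 3: the contraction.** Use the weight $\delta=\operatorname{dist}(\cdot,Z')$. Since $Z'$ is invariant, $\delta(\gamma_t(x)x)\le e^{nt}\delta(x)$. Since $x_0\in Z'$, (4) gives $\delta(\gamma_t(x)x)\le e^{-t}|x|$. Multiply the first bound by the $(n+1)$-st power of the second:

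$$\delta(\gamma_t(x)x)^{n+2}\le e^{-t}\,\delta(x)\,|x|^{n+1}.\tag{5}$$

The map $a$ is tempered, and its values are symmetric matrices of norm at most $n$. By Duhamel's formula, each derivative of $\gamma_t^{\pm1}$ is $O(e^{Mt}\delta^{-M})$ on bounded sets, for some $M$.

Let $\omega$ be a flat cochain. By the chain rule, (4) and (5), for each $I$ and $R$ there is an $M$ such that

$$|\partial_I\gamma_t^*\omega|+|\partial_Ih_t\omega|\le C_b\,e^{Mt}\delta^{-M}(e^{-t}\delta)^b$$

for every $b$, all $t\ge0$ and all $|x|\le R$. Thus $\gamma_t^*\omega\to0$, and $h_\infty\omega=\int_0^\infty h_t\omega\,dt$ is a flat cochain. Lemma 2 gives $\omega=dh_\infty\omega+h_\infty d\omega$. ∎

## 4. The semisimple strata

Fix $\mathfrak l$ of dimension $m$. Put $\Gamma=\Gamma_{\mathfrak l}$, $\mu=\lambda_{m+1}$ and $\Delta=\lambda_{m+1}-\lambda_m$.

On the open set $\{\Delta>0\}$, let $\Pi(x)$ be the spectral projector of $\operatorname{ad}x$ for the $m$ eigenvalues of smallest modulus. It is Nash and equivariant. Let $\Pi_{\mathfrak l}$ be the orthogonal projector onto $\mathfrak l$. Its stabilizer under conjugation is $N$. Put

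$$U=\Pi^{-1}(\Pi_{\mathfrak l}),\qquad V=V_{\mathfrak l}=G\cdot U,\qquad S_{\mathfrak l}=G\cdot\mathfrak c^\circ.$$

**Lemma 4.**

1. *$U$ is open in $\mathfrak l$, and $U\cap\mathfrak c=\mathfrak c^\circ$. The set $V\cong G\times_NU$ is open in $\mathfrak g$, and $\Delta$ is a weight for it.*
2. *$V\cap W_m=S_{\mathfrak l}\cong G\times_N\mathfrak c^\circ$. The set $W_m\setminus Z_{m+1}$ is the disjoint union of the relatively open Nash manifolds $S_{\mathfrak l}$ with $\dim\mathfrak l=m$.*
3. *$\mu$ is a weight for $S_{\mathfrak l}$ and for $\mathfrak c^\circ$. The fibre of $E_j$ at $z\in\mathfrak c^\circ$ is $P_j$.*

*Proof.* Since $x\in\ker\operatorname{ad}x\subset\operatorname{im}\Pi(x)$, we have $U\subset\mathfrak l$. For $u\in\mathfrak l$ with $\Delta(u)>0$, the projectors $\Pi(u)$ and $\Pi_{\mathfrak l}$ commute. Commuting projectors that are close enough are equal, so $U$ is open in $\mathfrak l$.

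For $u\in U$, the map $\operatorname{ad}u$ is invertible on $\mathfrak l^\perp$. Hence $U\cap\mathfrak c=\mathfrak c^\circ$, and $G\times U\to\mathfrak g$ is a submersion. So $V$ is open, and $\Pi:V\to G/N$ identifies it with $G\times_NU$.

An orthogonal projector has minimal Hilbert–Schmidt norm in its conjugacy class. In a representation of a real reductive group with a compatible inner product, an orbit containing a vector of minimal norm is closed [RS]. So $G\cdot\Pi_{\mathfrak l}$ is closed, and $V$ is closed in $\{\Delta>0\}$. This proves part 1.

If $u\in U$, then $u\notin Z_{m+1}$ and $\ker\operatorname{ad}u\subset\mathfrak l$. Thus $u\in W_m$ exactly when $u\in\mathfrak c$. The sets $V_{\mathfrak l}$ for non-conjugate $\mathfrak l$ of dimension $m$ are disjoint. This proves part 2.

By part 2, $S_{\mathfrak l}$ is closed in $\{\mu>0\}$. Also $\mathfrak c\cap\{\mu>0\}=\mathfrak c^\circ$ and $T_zS_{\mathfrak l}=\mathfrak l^\perp\oplus\mathfrak c$. This proves part 3. ∎

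Put $Y=G/L$. We need a Nash retraction of $Y$ onto $K/K_L$.

**Lemma 5.** *There is a Nash map $\gamma:Y\to\exp\mathfrak p$, factoring through $G/N$, such that $\gamma(ky)=k\gamma(y)k^{-1}$ for $k\in K$, $\gamma(y)y\in K/K_L$, and $\gamma=1$ on $K/K_L$.*

*Proof.* For $y=gL$ consider the manifold

$$\{hh^{\mathsf T}:h\in gL\}=\{ge^Xg^{\mathsf T}:X\in\mathfrak l\cap\mathfrak p\}.$$

It depends only on $gN$. The trace is positive and proper on it.

Any two of its points, and any tangent vector, lie on a curve $t\mapsto he^{tX}h^{\mathsf T}$ with $h\in gL$ and $X\in\mathfrak l\cap\mathfrak p$. Along this curve the second derivative of the trace is $\operatorname{tr}(hXe^{tX}Xh^{\mathsf T})$, which is positive for $X\ne0$. So the trace has a unique critical point $hh^{\mathsf T}$, and it is a nondegenerate minimum.

This point depends semialgebraically on $y$, and smoothly by the implicit function theorem. Put $\gamma(y)=(hh^{\mathsf T})^{-1/2}$. Then $\gamma(y)h\in K$ by the polar decomposition. Equivariance follows from uniqueness. At the base point the minimum is the identity, which minimizes the trace among positive matrices of determinant one. ∎

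Let $E_j=G\times_LP_j\subset Y\times\mathrm{Sym}^j\mathfrak g^*$. Restriction of arguments and evaluation at the base point give a chain map

$$\mathsf r:C(\mathfrak g,C^\infty(Y,E_j))^K\to D(P_j).$$

In the other direction, write $\gamma(y)y=kL$ with $k\in K$, and put

$$(\mathsf e\alpha)(\xi_1,\xi_2,\dots)(y)=\gamma(y)^{-1}k\cdot\alpha\big(k^{-1}J_\gamma(y)\xi_1,\ k^{-1}J_\gamma(y)\xi_2,\dots\big).$$

The vector generated by $J_\gamma(y)\xi$ at $kL$ is the derivative of $y\mapsto\gamma(y)y$ along $\xi_Y$. It is tangent to $K/K_L$, so the arguments of $\alpha$ lie in $\mathfrak k+\mathfrak l$. The formula does not depend on the choice of $k$, and $\mathsf e\alpha$ is Nash and $K$-invariant.

The definitions give $\mathsf e\mathsf r=\gamma^*$. Since $\gamma=1$ along $K/K_L$, we also have $\mathsf r\mathsf e=\mathrm{id}$. It follows that $\mathsf e$ is a chain map:

$$\mathsf ed=\mathsf ed\mathsf r\mathsf e=\gamma^*d\mathsf e=d\gamma^*\mathsf e=d\mathsf e.$$

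**Proposition 6.** *The maps (3) induce an isomorphism*

$$H^\bullet(\mathfrak g,I(Z_{m+1})/I(W_m))\cong\bigoplus_{\dim\mathfrak l=m}B_{\mathfrak l}^\bullet.$$

*Proof.* We have $\mathfrak c\subset W_m$ and $\mathfrak c\setminus\mathfrak c^\circ\subset Z_{m+1}$. So (3) induces a filtered chain map

$$C(\mathfrak g,I(Z_{m+1})/I(W_m))^K\to\bigoplus_{\dim\mathfrak l=m}\ \prod_j\big(\mathcal F(\mathfrak c^\circ)\otimes D(P_j)\big)^{\Gamma_{\mathfrak l}}.$$

The target has cohomology $\bigoplus B_{\mathfrak l}$. By averaging, taking $K$-invariants commutes with taking graded quotients. By Lemmas 1 and 4, it remains to show that each restriction map

$$\mathsf r:C(\mathfrak g,\mathcal F(S_{\mathfrak l},E_j))^K\to\big(\mathcal F(\mathfrak c^\circ)\otimes D(P_j)\big)^\Gamma$$

is a quasi-isomorphism.

The map $Y\times\mathfrak c^\circ\to S_{\mathfrak l}$, $(gL,z)\mapsto x=gz$, is a Nash covering with group $\Gamma$. We have $\mu(z)=\mu(x)$. We also have $|z|\le|x|$, because $\operatorname{ad}z$ is a normal matrix and so has minimal norm in its conjugacy class.

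Apply $\mathsf e$ with $z$ as a parameter. It is $\Gamma$-equivariant, since $\gamma$ factors through $G/N$. So it takes invariant elements to cochains on $S_{\mathfrak l}$. These cochains are flat. Indeed, locally they are finite sums of terms $f(z)(\mathsf e\alpha)(y)$ with $f$ flat, and the branches of $z$ and of $(\mathsf e\alpha)(y)$ are tempered. As before, $\mathsf r\mathsf e=\mathrm{id}$ and $\mathsf e\mathsf r=\gamma^*$.

Regard $\gamma$ as a Nash map on $S_{\mathfrak l}$, and put $a=\log\gamma$ and $\gamma_t=\exp(ta)$. At a positive matrix $p$, the derivatives of $\log p$ and of $p^t$ are bounded by powers of $|p|+|p^{-1}|$, uniformly for $|t|\le1$. This follows from Cauchy's integral formula. Hence $a$ and $\gamma_t^{\pm1}$ are tempered, uniformly for $0\le t\le1$.

The function $t\mapsto|\gamma_t(x)x|^2$ is a nonnegative combination of exponentials, so it is convex. Its values at $0$ and $1$ are $|x|^2$ and $|z|^2$. Therefore

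$$|\gamma_t(x)x|\le|x|,\qquad\mu(\gamma_t(x)x)=\mu(x)\qquad(0\le t\le1).$$

By the chain rule, $\int_0^1h_t\,dt$ preserves flat cochains. It also preserves $K$-invariance. By Lemma 2 it is a homotopy between the identity and $\mathsf e\mathsf r$. ∎

## 5. Global cocycles and the proof of Theorem A

**Proposition 7.** *Every element of $B_{\mathfrak l}$ equals $\rho_{\mathfrak l}[\omega]$ for a $K$-invariant cocycle $\omega$ with coefficients in $I(\mathfrak g\setminus V)$.*

*Proof.* The space $B_{\mathfrak l}$ is spanned by the elements $\sum_{w\in\Gamma}w\cdot(f\otimes[\alpha])$, where $f\in\mathcal F(\mathfrak c^\circ)[[q]]$ and $\alpha\in D(\mathbb R)$ is a cocycle. We realize such an element.

Let $d_i=\deg q_i$. For $v\in\mathfrak l'$, the coefficients of the characteristic polynomial of $\operatorname{ad}_{\mathfrak g}v$ are weighted homogeneous polynomials in $q(v)$. Hence $\lambda_n(v)\le C\max_i|q_i(v)|^{1/d_i}$. Put

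$$O=\{(z,t)\in\mathfrak c^\circ\times\mathbb R^r:\ |t_i|<(\varepsilon\mu(z))^{d_i}\text{ for all }i\}.$$

Choose $\varepsilon>0$ so that $(z,q(v))\in O$ implies $\lambda_n(v)<\mu(z)/3$.

For such $z$ and $v$, which commute, the eigenvalues of $\operatorname{ad}(z+v)$ have modulus less than $\mu(z)/3$ on $\mathfrak l$ and greater than $2\mu(z)/3$ on $\mathfrak l^\perp$. Thus

$$z+v\in U,\qquad\mu(z)\le3\Delta(z+v),\qquad\lambda_n(z)\le\tfrac32\lambda_n(z+v).\tag{6}$$

By Lemma 1 there is a smooth function $\varphi$ on $\mathfrak c\times\mathbb R^r$ that vanishes to infinite order outside $O$ and has Taylor series $f$ along $\mathfrak c^\circ\times\{0\}$.

On $G\times_LU$, the function $[g,z+v]\mapsto\varphi(z,q(v))$ is $G$-invariant. The pullback of $\mathsf e\alpha$ under the equivariant projection to $Y$ is a cocycle. Sum their product over the sheets of the $\Gamma$-covering $G\times_LU\to V$:

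$$\omega(x)=\sum_{[g,z+v]\mapsto x}\varphi(z,q(v))\,(\mathsf e\alpha)(gL).\tag{7}$$

This is a $K$-invariant cocycle on $V$.

We check that it is flat for the weight $\Delta$. Let $x$ range over a bounded part of $V$. Only sheets with $(z,q(v))\in O$ contribute to $\omega$ or to its derivatives at $x$.

On those sheets $z$ is bounded. Indeed, $\operatorname{ad}z$ is normal, its eigenvalues are bounded by (6), and $z$ has the same component as $x$ in the centre of $\mathfrak g$. By the definition of $O$, the vector $q(v)$ is then bounded too.

Since $\varphi$ vanishes to infinite order where $\mu(z)=0$, (Ł) shows that each derivative of $\varphi$ at these points is $O(\mu(z)^b)$ for every $b$. By (6), it is $O(\Delta(x)^b)$. The branches of $z$, $q(v)$ and $(\mathsf e\alpha)(gL)$ are tempered on $V$. So $\omega$ is flat, and it extends by zero to a smooth cocycle on $\mathfrak g$.

The sheets over $u\in U$ are $[w,w^{-1}u]$, where $w\in N\cap K$ runs through representatives of $\Gamma$. Hence $\rho_{\mathfrak l}[\omega]=\sum_ww\cdot(f\otimes[\alpha])$. ∎

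**Proof of Theorem A.** Put $I_m=I(Z_{m+1})$, so that $I_0=0$ and $I_n=C^\infty(\mathfrak g)$. By Propositions 3 and 6, the maps $\rho_{\mathfrak l}$ identify $H(\mathfrak g,I_m/I_{m-1})$ with $\bigoplus_{\dim\mathfrak l=m}B_{\mathfrak l}$.

The cocycles of Proposition 7 have coefficients in $I_m$. By Lemma 4, a cocycle constructed for one $\mathfrak l$ maps to zero in the other summands. So $H(\mathfrak g,I_m)\to H(\mathfrak g,I_m/I_{m-1})$ is onto in every degree. The long exact sequence therefore breaks into short exact sequences

$$0\to H(\mathfrak g,I_{m-1})\to H(\mathfrak g,I_m)\xrightarrow{\ (\rho_{\mathfrak l})\ }\bigoplus_{\dim\mathfrak l=m}B_{\mathfrak l}\to0.$$

Descending induction on $m$ identifies $H(\mathfrak g,I_m)$ with $\mathrm{Fil}_m$.

Finally, averaging over $K$ followed by $\rho_{\mathfrak l}$ is a continuous map from cocycles to a Fréchet space. The coboundaries are the common kernel of these maps, so they form a closed subspace. ∎

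## 6. Proof of Theorem B

We use three facts from [LLMP].

- For every Lie algebra, $H^k_{LJ}(\mathfrak g^*)\cong H^k_\pi\oplus H_\pi^{k-1}$ (§3.3.2, after Lichnerowicz).
- The Lichnerowicz–Jacobi complex of $\mathbb S(\mathfrak g)$ is isomorphic to $C(\mathfrak g,C^\infty(\mathbb S(\mathfrak g)))$. The isomorphism, constructed in §3.6, does not use compactness. It is linear over functions, so it restricts to open subsets.
- If $\mathfrak g$ is unimodular, then $\mathfrak g^*$ and $\mathbb S(\mathfrak g)$ are unimodular Jacobi manifolds (§§4.4.2, 4.7). Hence so are their open subsets. On a unimodular Jacobi manifold of dimension $d$ one has $H_k^{LJ}\cong H_{LJ}^{d+1-k}$ (§4.2, after [V]).

Reductive Lie algebras are unimodular. This gives part 1 and the duality in part 2.

By Euler's identity, $\Sigma=\{Q=1\}$ is a regular level set. It is equivariantly diffeomorphic to $\mathbb S^\circ(\mathfrak g)$. We have an exact sequence of $\mathfrak g$-modules

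$$0\to C^\infty(\mathfrak g)\xrightarrow{\,Q-1\,}C^\infty(\mathfrak g)\to C^\infty(\Sigma)\to0.\tag{8}$$

Fix $\chi\in C_c^\infty(0,\infty)$ with $\chi(1)=1$. For $f\in\mathcal F(\mathfrak c^\circ\cap\mathbb S)$ put $\tilde f(z)=\chi(Q(z))f(z/|z|)$. Extend this operation coefficientwise to power series. Consider the $\Gamma_{\mathfrak l}$-equivariant map

$$\mathcal F(\mathfrak c^\circ\cap\mathbb S)[[q]]\oplus\mathcal F(\mathfrak c^\circ)[[q]]\to\mathcal F(\mathfrak c^\circ)[[q]],\qquad(f,u)\mapsto\tilde f+(Q|_{\mathfrak l}-1)u.$$

On the graded quotients for the degree in $q$, the factor $Q|_{\mathfrak l}$ acts as $Q|_{\mathfrak c}$. This function is homogeneous and positive away from $0$, and $\mathfrak c^\circ$ is a cone. Hadamard's lemma in the radial variable shows that the map is bijective on each graded quotient. By completeness it is bijective. When $\mathfrak c=0$, the first summand is zero and $Q|_{\mathfrak l}-1$ is a unit.

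Thus $Q-1$ is injective on each $B_{\mathfrak l}$, and its cokernel is the space stated in the theorem. By Theorem A and the snake lemma, $Q-1$ is injective on $H_\pi$, and $H_\pi/(Q-1)H_\pi$ has these cokernels as filtration quotients. The long exact sequence of (8) completes the proof. ∎

## 7. Proof of Theorem C

The Hochschild–Serre spectral sequence for the ideal $\mathfrak k\subset\mathfrak k\oplus\mathfrak l$ has $E_2^{a,b}=H^a(\mathfrak l,\mathfrak k\cap\mathfrak l)\otimes H^b(\mathfrak k)$ and converges to $A_{\mathfrak l}$. If $\mathfrak k$ is semisimple, then $H^1(\mathfrak k)=H^2(\mathfrak k)=0$. Since $(\mathfrak l,\mathfrak k\cap\mathfrak l)$ is a symmetric pair, in that case

$$A_{\mathfrak l}^2\cong\big(\Lambda^2(\mathfrak l\cap\mathfrak p)^*\big)^{\mathfrak k\cap\mathfrak l}.\tag{9}$$

**Vanishing.** Assume condition 3. Then $\mathfrak k$ is semisimple, and by Theorems A and B it suffices to show that (9) vanishes for all $\mathfrak l$. This is clear for compact $\mathfrak g$.

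Otherwise $\mathfrak p=\mathbb R^{2j+1}$. If $\mathfrak c\cap\mathfrak p\ne0$, then $\mathfrak l\cap\mathfrak p$ is a line, because the real rank is one. If $\mathfrak c\subset\mathfrak k$, then $\mathfrak l\cap\mathfrak p$ is the kernel of the skew-symmetric operator $\operatorname{ad}z$ on $\mathfrak p$, for $z\in\mathfrak c^\circ$. It has odd dimension, and $\mathfrak k\cap\mathfrak l$ contains its full orthogonal Lie algebra. In neither case is there a nonzero invariant 2-form.

**Non-vanishing.** Suppose that $\mathfrak c\ne0$, that $A_{\mathfrak l}^2\ne0$, and that the elements of $\Gamma_{\mathfrak l}$ acting trivially on $\mathfrak c$ also act trivially on $A_{\mathfrak l}^2$. Take a small bump function at a generic point of $\mathfrak c^\circ$, or of $\mathfrak c^\circ\cap\mathbb S$. Tensor it with a nonzero class and average over $\Gamma_{\mathfrak l}$. The result is nonzero, so conditions 1 and 2 both fail. We find such an $\mathfrak l$ in two cases.

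*Case (a): the real rank is at least two, or it is one and $\mathfrak k$ is not semisimple.* Take a maximally split Cartan subalgebra and use (2).

*Case (b): $\mathfrak g$ is noncompact, $\mathfrak k$ is semisimple, and $\mathfrak k$ contains a Cartan subalgebra $\mathfrak t$ of $\mathfrak g$.* Let $\mathfrak c\subset\mathfrak t$ be the kernel of a noncompact root. Its centralizer is

$$\mathfrak l=\mathfrak c\oplus\mathfrak{sl}_2(\mathbb R),\qquad\mathfrak k\cap\mathfrak l=\mathfrak t.\tag{10}$$

Here $\mathfrak c\ne0$, since $\mathfrak g\ne\mathfrak{sl}_2(\mathbb R)$. By (9), $A_{\mathfrak l}^2=\mathbb R$. The centralizer of a torus in a compact connected group is connected, so $Z_K(\mathfrak c)$ is the maximal torus $T=K_L$. Hence $\Gamma_{\mathfrak l}$ acts faithfully on $\mathfrak c$.

The simple algebras of real rank one are $\mathfrak{so}(j,1)$, $\mathfrak{su}(j,1)$, $\mathfrak{sp}(j,1)$ and $\mathfrak f_{4(-20)}$. Among them only the algebras $\mathfrak{so}(2j+1,1)$ lack a compact Cartan subalgebra. So (a) and (b) cover every $\mathfrak g$ that violates condition 3. ∎

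## 8. Proof of Theorem D

Take $\mathfrak l$ as in (10). We change the symplectic areas of the orbits in $S_{\mathfrak l}$ in a way that is incompatible with dilations.

For $\tau\in\mathfrak t$, let $\sigma_\tau$ be the closed invariant 2-form on $K/T$ given at the base point by $\kappa(\tau,[\cdot,\cdot])$. Since $\mathfrak k$ is semisimple, $\tau\mapsto[\sigma_\tau]$ is an isomorphism $\mathfrak t\to H^2(K/T,\mathbb R)$.

Let $\Omega$ be the leafwise symplectic form of the linear Poisson structure $\pi$. We choose signs so that, for $z\in\mathfrak c^\circ$, its pullback by $kT\mapsto kz$ is $\sigma_z$. Let $\tau_0$ span $\mathfrak t\cap\mathfrak l'$. Then $\mathfrak t=\mathfrak c\oplus\mathbb R\tau_0$, and each $w\in\Gamma$ acts on $\tau_0$ by a sign $\epsilon(w)$.

**The deformation.** Since $\Gamma$ acts faithfully on $\mathfrak c$, there is a nonzero bump function $\chi$ on $\mathfrak c^\circ\cap\mathbb S$ whose support is disjoint from its nontrivial $\Gamma$-translates. Put

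$$f(z)=e^{-1/|z|}\chi(z/|z|),\qquad f_1(z)=\sum_{w\in\Gamma}\epsilon(w)f(w^{-1}z).$$

Both lie in $\mathcal F(\mathfrak c^\circ)$. The function $f_1$ vanishes to infinite order at $0$, but it is not identically zero on any neighbourhood of $0$.

Let $\varpi$ be the pullback of $\sigma_{\tau_0}$ by the retraction $Y\to K/T$ of Lemma 5. It is a closed Nash 2-form. Choose $\varphi$ for $f$ as in Proposition 7. Define a 2-form $\beta$ on $V$ by formula (7), with the pullback of $\varpi$ in place of $\mathsf e\alpha$.

The estimates following (7) apply unchanged. So $\beta$ extends to a smooth 2-form on $\mathfrak g$ that vanishes to infinite order outside $V$, in particular at $0$. Its pullback to every orbit is closed, because $\varphi(z,q(v))$ is invariant.

Near $0$, the gauge transform of $\pi$ by $\beta$ (compare [SW]) is a smooth bivector field $\pi'$. It is tangent to every orbit, and on each orbit it is the inverse of the closed form $\Omega+\beta$. Hence $\pi'$ is Poisson. It has the same Taylor series at $0$ as $\pi$.

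For $z\in\mathfrak c^\circ$, the form $\Omega+\beta$ pulls back to a closed form on all of $Y\times\{z\}$. Summing over the sheets as in Proposition 7, its restriction to $K/T$ is

$$\sigma_{z+f_1(z)\tau_0}.\tag{11}$$

**The obstruction.** Suppose that $\pi'$ is linearizable at $0$. Transport the dilations $x\mapsto e^tx$ through a linearization. This gives a local flow $\psi_t$ near $0$ that maps leaves to leaves and satisfies $\psi_t^*(\Omega+\beta)=e^t(\Omega+\beta)$ on them.

Fix a small $z\in\mathfrak c^\circ$. For small $|t|$, the compact set $\psi_t(Kz)$ lies in $V$ and in a single leaf of codimension $m=\dim\mathfrak l$. By Lemma 4 it lies in a single orbit in $S_{\mathfrak l}$.

Lift the homotopy $kT\mapsto\psi_t(kz)$ to the covering $Y\times\mathfrak c^\circ$. We obtain maps $K/T\to Y\times\{z(t)\}$ whose first components are homotopic to the inclusion. Comparing cohomology classes by (11) gives

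$$z(t)+f_1(z(t))\tau_0=e^t\big(z+f_1(z)\tau_0\big).$$

Thus $z(t)=e^tz$ and $f_1(e^tz)=e^tf_1(z)$ for small $|t|$. This holds for every small $z\in\mathfrak c^\circ$. So $f_1(z)/|z|$ is constant along rays near $0$. Since $f_1$ vanishes to infinite order at $0$, it vanishes near $0$, a contradiction. ∎

## References

[AG] A. Aizenbud, D. Gourevitch, *Smooth transfer of Kloosterman integrals (the Archimedean case)*, Amer. J. Math. 135 (2013).

[AGKL] A. Aizenbud, D. Gourevitch, B. Krötz, G. Liu, *Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture*, arXiv:1403.5917.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BL] H. Bursztyn, H. Lima, *Poisson cohomology of "book" Poisson structures*, arXiv:2603.17277.

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.

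[C] J. Conn, *Normal forms for smooth Poisson structures*, Ann. of Math. 121 (1985).

[DZ] J.-P. Dufour, N. T. Zung, *Poisson Structures and Their Normal Forms*, Birkhäuser, 2005.

[GW] V. Ginzburg, A. Weinstein, *Lie–Poisson structure on some Poisson Lie groups*, J. Amer. Math. Soc. 5 (1992).

[HZ] D. Hoekstra, F. Zeiser, *Poisson cohomology of 3D Lie algebras*, arXiv:2211.04122.

[LLMP] M. de León, B. López, J. C. Marrero, E. Padrón, *Lichnerowicz–Jacobi cohomology and homology of Jacobi manifolds: modular class and duality*, arXiv:math/9910079.

[MZ1] I. Mărcuț, F. Zeiser, *The Poisson cohomology of $\mathfrak{sl}_2^*(\mathbb R)$*, arXiv:1911.11732.

[MZ2] I. Mărcuț, F. Zeiser, *The Poisson linearization problem for $\mathfrak{sl}_2(\mathbb C)$*, Part I (arXiv:2212.07512) and Part II.

[RS] R. Richardson, P. Slodowy, *Minimum vectors for real reductive algebraic groups*, J. London Math. Soc. 42 (1990).

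[SW] P. Ševera, A. Weinstein, *Poisson geometry with a 3-form background*, Progr. Theoret. Phys. Suppl. 144 (2001).

[V] I. Vaisman, *The BV-algebra of a Jacobi manifold*, Ann. Polon. Math. 73 (2000).

[W] A. Weinstein, *Poisson geometry of the principal series and nonlinearizable structures*, J. Differential Geom. 25 (1987).
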